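\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\title[Cliques and spherical Fourier decay]{Cliques and sharp spherical Fourier decay in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bA}{\mathbf{A}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
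\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
Let $\beta_{d}(\alpha)$ be the optimal decay rate of the spherical $L^{2}$-averages of Fourier transforms of $\alpha$-dimensional measures in $\R^{d}$. Mattila proved in 1987 that $\beta_{d}(\alpha) = \alpha$ for $\alpha \leq (d - 1)/2$, and posed the problem of finding the remaining values. We prove that in all sufficiently high dimensions
$$\beta_{d}(\alpha) = \alpha, \qquad 0 < \alpha \leq \tfrac{d}{2} - d^{-c},$$
where $c > 0$ is absolute. The range is asymptotically optimal, since the identity is known to fail for $\alpha > d/2$. For the paraboloid it fails for every $\alpha > (d - 1)/2$. The proof decomposes the support of the measure into cliques for the Fourier transform, and analyses their geometry.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the average decay, over large spheres, of Fourier transforms of fractal measures. We write $e(u) = e^{2\pi i u}$ and $\hat{\mu}(\xi) = \int e(-x \cdot \xi) \, d\mu(x)$, and $\sigma$ is the surface measure on $S^{d - 1}$.

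\begin{definition}[Decay rate] An \emph{$\alpha$-Frostman measure} is a Borel measure $\mu$ on the unit ball of $\R^{d}$ which gives mass at most $r^{\alpha}$ to every ball of radius $r$. For $\alpha \in (0,d)$, let $\beta_{d}(\alpha)$ be the supremum of the numbers $\beta$ such that all $\alpha$-Frostman measures satisfy
\begin{displaymath} \int_{S^{d - 1}} |\hat{\mu}(r\omega)|^{2} \, d\sigma(\omega) \lesssim_{d,\alpha,\beta} r^{-\beta}\mu(\R^{d}), \qquad r \geq 2. \end{displaymath}
\end{definition}

The problem of computing $\beta_{d}(\alpha)$ is due to Mattila \cite{Ma87}, who used these averages to study distance sets and intersections. One always has $\beta_{d}(\alpha) \leq \alpha$, see \cite[Chapter 15]{Ma15}. The planar case was completed by Wolff \cite{Wo}. For $d \geq 3$, the best lower bounds that we know of are the following.

\begin{thm}[Mattila \cite{Ma87}, Du--Zhang \cite{DZ}]\label{t:known} For $d \geq 3$,
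\begin{displaymath} \beta_{d}(\alpha) \geq \begin{cases} \alpha, & 0 < \alpha \leq (d - 1)/2, \\ (d - 1)/2, & (d - 1)/2 \leq \alpha \leq d/2, \\ (d - 1)\alpha/d, & d/2 \leq \alpha < d. \end{cases} \end{displaymath}
\end{thm}

The third line is the outcome of a long development in restriction theory, see for instance \cite{Er,LR,DZ}. The first two lines date from 1987. They use nothing about the sphere except the bound $|\hat{\sigma}(x)| \lesssim |x|^{-(d - 1)/2}$. How far does the identity $\beta_{d}(\alpha) = \alpha$ really extend? Write
\begin{displaymath} \alpha_{d} := \sup\{\alpha \in (0,d) : \beta_{d}(\alpha) = \alpha\}. \end{displaymath}
For $d \in \{2,3\}$, Knapp type examples show that $\alpha_{d} = (d - 1)/2$. For $d \geq 4$, lattice examples of Luc\`a and Rogers \cite{LR}, building on Iosevich and Rudnev \cite{IR}, give
\begin{equation}\label{e:LR} \beta_{d}(\alpha) \leq \alpha - 1 + \tfrac{2(d - \alpha)}{d} < \alpha, \qquad d/2 < \alpha < d. \end{equation}
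So, $(d - 1)/2 \leq \alpha_{d} \leq d/2$. Our main result closes this gap as $d \to \infty$.

\begin{thm}\label{main} There exist absolute constants $c > 0$ and $d_{0} \in \N$, with $d_{0}^{-c} < \tfrac{1}{2}$, such that the following holds. Let $d \geq d_{0}$ and $0 < \alpha \leq d/2 - d^{-c}$, and let $\mu$ be an $\alpha$-Frostman measure on $\R^{d}$. Then, for $r \geq 2$ and $g \in L^{2}(\sigma)$,
\begin{equation}\label{e:extension} \int |\widehat{g\sigma}(rx)|^{2} \, d\mu(x) \lesssim_{d} r^{-\alpha}(\log r)^{C_{d}}\|g\|_{L^{2}(\sigma)}^{2}, \end{equation}
and
\begin{equation}\label{e:decay} \int_{S^{d - 1}} |\hat{\mu}(r\omega)|^{2} \, d\sigma(\omega) \lesssim_{d} r^{-\alpha}(\log r)^{C_{d}}\mu(\R^{d}). \end{equation}
In particular, $\beta_{d}(\alpha) = \alpha$. \end{thm}

Let $\beta_{d}^{\mathrm{par}}(\alpha)$ be the decay rate obtained by replacing $S^{d - 1}$ with the truncated elliptic paraboloid.

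\begin{cor}\label{cor} Let $d \geq d_{0}$. Then:
\begin{itemize}
\item[(i)] $d/2 - d^{-c} \leq \alpha_{d} \leq d/2$.
\item[(ii)] The inequality in Theorem \ref{t:known} is strict for $(d - 1)/2 < \alpha \leq (d + 1)/2 - d^{-c}$.
\item[(iii)] $\beta_{d}(\alpha) > \beta_{d}^{\mathrm{par}}(\alpha)$ for $(d - 1)/2 < \alpha \leq d/2 - d^{-c}$.
\end{itemize}
\end{cor}

\begin{remark} Theorem \ref{t:known} also holds for the paraboloid. By (iii), no argument which treats all positively curved surfaces alike can prove Theorem \ref{main}. We use that the sphere is a level set of a definite quadratic form in all $d$ variables. \end{remark}

Here is the idea of the proof. On the region $|x - y| \sim 1$, the kernel $\hat{\sigma}(R(x - y))$ is a superposition of the functions $R^{-d/2}e(\lambda|x - y|^{2}/2)$ with $|\lambda| \sim R$. If only $R^{\epsilon}$ unit intervals of values $\lambda$ mattered for each pair $(x,y)$, the kernel would effectively have size $R^{\epsilon - d/2}$. Mattila's argument would then work up to $\alpha = d/2 - \epsilon$. We cut the support of $\mu$ into pieces in such a way that a value $\lambda$ matters for two pieces $A,B$ only if $A \times \lambda B$ is a clique in the following sense.

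\begin{definition}[$K$-clique]\label{d:clique} For non-empty bounded sets $A,B \subset \R^{d}$, let $\gamma(A,B)$ be the infimum of $\sup_{a \in A} \|u_{a}\| \cdot \sup_{b \in B} \|v_{b}\|$ over all families of vectors in a complex Hilbert space satisfying
\begin{displaymath} e(a \cdot b) = \langle u_{a},v_{b} \rangle, \qquad a \in A, \, b \in B. \end{displaymath}
We call $A \times B$ a \emph{$K$-clique} if $\gamma(A,B) \leq K$. \end{definition}

The basic $1$-cliques are pieces of dual lattices, and pieces of orthogonal subspaces. They behave differently when one factor is dilated. For lattices the clique property survives only few dilations, whereas for orthogonal subspaces it survives all of them. The next proposition says that the second kind of behaviour is ruled out by a colouring with a bounded number of colours.

\begin{definition}[$(R,K)$-spread set] Let $A_{T}$ denote the open $(1/T)$-neighbourhood of $A$, and let $|\cdot|$ be Lebesgue measure. A finite union $A \subset [0,1)^{d}$ of dyadic cubes is \emph{$(R,K)$-spread} if
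\begin{displaymath} |A_{T}| \geq K^{-1}T^{-d/2}, \qquad 1 \leq T \leq R. \end{displaymath}
\end{definition}

\begin{proposition}\label{p:colour} There exists an absolute constant $C_{1} \geq 1$ such that for all $d \geq 2$ and $\epsilon \in (0,\tfrac{1}{2}]$ there are $N = N(d,\epsilon)$ and $R_{0} = R_{0}(d,\epsilon)$ with the following property. Let $R \geq R_{0}$ and $R \leq K \leq R^{\epsilon^{C_{1}}d}$. Then the $(R,K)$-spread sets can be coloured with $N$ colours so that whenever $A,B$ have the same colour, and $I \subset \R$ is an interval of length $R$, every $1$-separated subset of
\begin{displaymath} \{t \in I : A \times tB \text{ is a $K$-clique}\} \end{displaymath}
has fewer than $R^{\epsilon}$ elements. \end{proposition}

We will apply this with $K = R^{C}$ for an absolute constant $C$, and that is why $d$ has to be large. The spherical average is a positive semidefinite quadratic form in $\mu$, so the interaction between two different colours never needs to be estimated directly.

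\subsection{Related work and further problems} The plan of the proof comes from Orponen and Yi \cite{OY}, who studied incidences between points and lines in the plane. They showed that a near-extremal Katz--Tao configuration can be exhausted by large cliques, and that a clique is concentrated on a rectangle. A key device in their argument is to pass to a scale where a given set is non-concentrated, and to apply there an estimate of sum-product type. All three ingredients have counterparts below, although we do not use the results of \cite{OY}.

Several other ideas are borrowed. The quantity $\gamma(A,B)$ is the classical $\gamma_{2}$-norm of the matrix $(e(a \cdot b))$, see \cite{Pi}. The identity behind Lemma \ref{l:correlation} is a form of the reproducing formula of time-frequency analysis \cite{Gr}. Dyatlov and Zahl \cite{DyZ} showed that small additive energy improves the uncertainty principle, and Iosevich and Liu \cite{IL} used additive energy for distance sets of Cartesian products. Writing the kernel of a sphere as an integral of Schr\"odinger kernels, and treating one part pointwise and another in $L^{2}$, is familiar from the circle method, as in Bourgain's work \cite{Bo}.

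Falconer's distance conjecture, one of Mattila's motivations, was recently proved by OpenAI \cite{OA}, see also \cite{BIY}. That argument discards certain pairs of points and directions, depending on the measure. As far as we know, it gives no new information on $\beta_{d}(\alpha)$, and we make no use of it.

Theorem \ref{main} does not solve Mattila's problem in full. It leaves open the value of $\beta_{d}(\alpha)$ for $\alpha > d/2 - d^{-c}$, and in particular whether $\alpha_{d} = d/2$ exactly. Upper bounds for $\alpha > d/2$ can be found in \cite{Du}. The constants $c$ and $d_{0}$ are effective but very poor, so we say nothing about small $d \geq 4$.

\subsection{Outline of the paper} Section \ref{s:prelim} contains the rules for computing with cliques, and the external results that we need. It ends with Proposition \ref{p:box}, which locates a set with many small sumsets $D + \theta D$ in a rectangular box. In Section \ref{s:main} we deduce Theorem \ref{main} from Proposition \ref{p:colour}. Corollary \ref{cor} and Proposition \ref{p:colour} are proved in Section \ref{s:colour}.

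\section{Preliminaries}\label{s:prelim}

\subsection{Notation and Katz--Tao sets} The constants in $\lesssim$, $\gtrsim$, $\sim$ may depend on $d$ and on the exponents $\epsilon,s$ appearing below. In contrast, \emph{the constants in the notation $O(\cdot)$ are absolute}. This distinction is essential. We write $\# P$ for cardinality, $|P|_{\delta}$ for the $\delta$-covering number, $\mathcal{H}^{m}$ for Lebesgue measure on an $m$-plane, and $\B(r)$ for the open ball of radius $r$ centred at the origin. Elements of $L^{2}(X)$ are extended by zero outside $X$.

\begin{definition}[Katz--Tao $\alpha$-set] A finite union $X \subset \R^{d}$ of dyadic unit cubes is a \emph{Katz--Tao $\alpha$-set} if $|X \cap Q| \leq 2\ell(Q)^{\alpha}$ for all dyadic cubes $Q$ of side-length $\ell(Q) \geq 1$. \end{definition}

\subsection{Cliques}

\begin{lemma}\label{l:gamma} The following hold for non-empty bounded subsets of $\R^{d}$.
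\begin{itemize}
\item[(a)] $\gamma(A,B) = \gamma(B,A)$ is increasing in both sets, and is unchanged if $A$ is replaced by $x \pm A$. Moreover, $\gamma(tA,B) = \gamma(A,tB)$ for $t \in \R$.
\item[(b)] $\gamma(A + A',B) \leq \gamma(A,B)\gamma(A',B)$, and $\gamma(A^{1} \cup \ldots \cup A^{n},B) \leq n \max_{i} \gamma(A^{i},B)$.
\item[(c)] $\gamma(A,B) \leq \exp(2\pi \sup_{a \in A} |a| \cdot \sup_{b \in B}|b|)$.
\item[(d)] $|A||B| \leq \gamma(A,B)^{2}$, if $A$ and $B$ are Borel.
\end{itemize}
\end{lemma}

\begin{proof} For (a), conjugate the vectors, or multiply them by unimodular scalars. For the first part of (b), fix a representation $a + a'$ of each point of $A + A'$, and use the vectors $u_{a} \otimes u_{a'}'$ and $v_{b} \otimes v_{b}'$. For the second part, take the direct sum of the $n$ Hilbert spaces, after normalising $\|u_{a}\| \leq 1$. For (c), rescale so that the two suprema agree, expand $e(a \cdot b)$ in a power series, and use $(a \cdot b)^{n} = \langle a^{\otimes n},b^{\otimes n} \rangle$.

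For (d), take a representation as in Definition \ref{d:clique}. Project the vectors $u_{a}$ to the closed span of the $v_{b}$, and then project the $v_{b}$ to the closed span of the new $u_{a}$. This preserves the inner products and does not increase the norms. Both families are now weakly continuous, hence measurable with separable range. By the vector-valued Plancherel theorem,
\begin{displaymath} |A||B| = \int_{B}\int_{A} \langle u_{a},v_{b} \rangle e(-a \cdot b) \, da \, db \leq \|u\|_{L^{2}(A)}\|v\|_{L^{2}(B)}. \end{displaymath}
Taking the infimum gives $|A||B| \leq \gamma(A,B)(|A||B|)^{1/2}$. \end{proof}

Two sets with small difference sets can interact substantially only if they form a clique:

\begin{lemma}\label{l:correlation} Let $A,B$ be finite unions of cubes, $h \in L^{2}(A)$, $k \in L^{2}(B)$, and $t \in \R$. Then,
\begin{displaymath} \Big| \iint h(a)k(b)e(-t a \cdot b) \, da \, db \Big| \leq \frac{(|A - A||B - B|)^{1/2}}{\gamma(A,tB)}\|h\|_{2}\|k\|_{2}. \end{displaymath}
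\end{lemma}

\begin{proof} Call the integral $S$, and fix $x \in A$, $y \in B$. Replacing $(a,b)$ by $(x - a,y - b)$, we find
\begin{displaymath} S \, e(t x \cdot y) = \iint_{(A - A) \times (B - B)} [h(x - a)e(t x \cdot b)] \, [k(y - b)e(t a \cdot (y - b))] \, da \, db. \end{displaymath}
As an element of $L^{2}((A - A) \times (B - B))$, the first bracket depends only on $x$, and has norm $\|h\|_{2}|B - B|^{1/2}$. The second depends only on $y$, and has norm $\|k\|_{2}|A - A|^{1/2}$. Hence $|S|\gamma(A,tB)$ is at most the product of these norms. \end{proof}

\subsection{Additive combinatorics} We need three standard results. The first is Ruzsa's covering lemma: if $D,D' \subset \R^{d}$ are non-empty, bounded and open, then
\begin{equation}\label{e:ruzsa} D \text{ is covered by at most } |D + D'|/|D'| \text{ translates of } D' - D'. \end{equation}
To see this, choose a maximal disjoint family of sets $x + D'$ with $x \in D$.

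The second is the Balog--Szemer\'edi--Gowers theorem, see \cite[Section 2.5]{TV}. For a finite set $P \subset \Z^{d}$, let $E(P)$ be the number of solutions to $p_{1} + p_{2} = p_{3} + p_{4}$ in $P$.

\begin{thm}\label{t:BSG} If $M \geq 2$ and $E(P) \geq (\# P)^{3}/M$, then some $P' \subset P$ satisfies $\# P' \geq M^{-O(1)}\# P$ and $\#(P' - P') \leq M^{O(1)}\# P$. \end{thm}

The third is Bourgain's discretised sum-product theorem, in the explicit form due to Guth, Katz, and Zahl \cite[Theorem 1.1$'$]{GKZ}.

\begin{thm}\label{t:GKZ} Let $s \in (0,1)$ and $\tau < s(1 - s)/(28 + 12s)$. Let $\Theta \subset [1,2]$ be a $\delta$-separated set with $\# \Theta = \delta^{-s}$, and assume that $\#(\Theta \cap J) \leq C|J|^{s}\# \Theta$ for all intervals $J$ with $|J| \geq \delta$. Then,
\begin{displaymath} |\Theta + \Theta|_{\delta} + |\Theta \cdot \Theta|_{\delta} \gtrsim_{s,\tau,C} \delta^{-s - \tau}. \end{displaymath}
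\end{thm}

\subsection{Finding boxes} We will use Guth's endpoint multilinear Kakeya inequality \cite{Gu} in its form with determinants, see \cite[Theorem 6]{BG} or \cite[Theorem 1]{CV}.

\begin{thm}\label{t:kakeya} Let $\mathcal{U}$ be a finite family of $r$-neighbourhoods of lines in $\R^{d + 1}$, and let $\omega(U)$ be a unit vector parallel to $U \in \mathcal{U}$. Then,
\begin{displaymath} \int_{\R^{d + 1}} \Big( \sum_{U_{0},\ldots,U_{d} \in \mathcal{U}} |\det(\omega(U_{0}),\ldots,\omega(U_{d}))| \prod_{j = 0}^{d} \mathbf{1}_{U_{j}} \Big)^{1/d} \lesssim r^{d + 1}(\# \mathcal{U})^{(d + 1)/d}. \end{displaymath}
\end{thm}

The point of the next proposition is that the powers of $M$ do not grow with $d$.

\begin{proposition}\label{p:box} Let $D \subset \B(2\sqrt{d})$ be a non-empty open set with $|\partial D| = 0$. Let $\Theta \subset [0,1]$ have positive measure, and assume that $|D + \theta D| \leq M|D|$ for all $\theta \in \Theta$. Then there exists an open rectangular box $\cE$, with all sides at most $1$, such that
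\begin{displaymath} |\cE| \lesssim M|\Theta|^{-d}|D| \quad \text{and} \quad |D \cap \cE| \gtrsim |D|/M. \end{displaymath}
\end{proposition}

\begin{proof} Write $D(x,\theta) := \{v \in D : x - \theta v \in D\}$, and for $S \subset \R^{d}$ let
\begin{displaymath} J(S) := \int_{S} \cdots \int_{S} |\det(v_{1} - v_{0},\ldots,v_{d} - v_{0})| \, dv_{0} \cdots dv_{d}. \end{displaymath}
We claim that
\begin{equation}\label{e:kinetic} \int_{0}^{1}\int_{\R^{d}} J(D(x,\theta))^{1/d} \, dx \, d\theta \lesssim |D|^{2(d + 1)/d}. \end{equation}
For small $r > 0$, apply Theorem \ref{t:kakeya} to the $(\sqrt{d}\,r)$-neighbourhoods of the lines $\{(a + \theta v,\theta) : \theta \in \R\}$ with $a,v \in D \cap r\Z^{d}$. The right hand side is $\lesssim r^{-(d + 1)}|D|^{2(d + 1)/d}$. The determinant of $d + 1$ directions is comparable to $|\det(v_{1} - v_{0},\ldots,v_{d} - v_{0})|$. Fix $(x,\theta)$ and a compact subset of the open set $D(x,\theta)$. Once $r$ is small, every $v \in r\Z^{d}$ in this subset is the slope of a tube containing $(x,\theta)$. Thus, after multiplication by $r^{d + 1}$, the integrand has lower limit $\gtrsim J(D(x,\theta))^{1/d}$ as $r \to 0$. Fatou's lemma gives \eqref{e:kinetic}.

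For $\theta \in \Theta$, the function $x \mapsto |D(x,\theta)|$ has integral $|D|^{2}$ and vanishes outside $D + \theta D$. So, at least half of the integral comes from points with $|D(x,\theta)| \geq |D|/(2M)$. Let $\Delta_{0}$ be the infimum of $J(S)/|S|^{d + 1}$ over the corresponding sets $S = D(x,\theta)$, $\theta \in \Theta$. Then \eqref{e:kinetic} yields
\begin{displaymath} |\Theta| \cdot \Delta_{0}^{1/d}(|D|/M)^{1/d}|D|^{2} \lesssim |D|^{2(d + 1)/d}. \end{displaymath}
Consequently, there is an open set $S \subset D$ with
\begin{displaymath} |S| \geq |D|/(2M) \quad \text{and} \quad \Delta := J(S)/|S|^{d + 1} \lesssim M|\Theta|^{-d}|D|. \end{displaymath}

Choose $v_{0},\ldots,v_{d + 1}$ independently and uniformly from $S$. Let $V_{j}$ be $d!$ times the volume of the simplex spanned by the points other than $v_{j}$. Each $V_{j}$ is almost surely positive and has mean $\Delta$. By symmetry and Markov's inequality, the event
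\begin{displaymath} \max_{j} V_{j} = V_{d + 1} \leq (2d + 4)\Delta \end{displaymath}
has probability at least $1/(2d + 4)$. On this event, the barycentric coordinates $\pm V_{j}/V_{d + 1}$ of $v_{d + 1}$ lie in $[-1,1]$, so
\begin{displaymath} v_{d + 1} \in v_{0} + \sum_{j = 1}^{d} [-1,1] \cdot (v_{j} - v_{0}). \end{displaymath}
Fixing $v_{0},\ldots,v_{d}$ suitably, we obtain a parallelepiped of volume $\lesssim \Delta$ and diameter $\lesssim 1$ which meets $S$ in measure $\gtrsim |S|$. By John's theorem it lies in a rectangular box of comparable volume and diameter. Cut this box into $\lesssim 1$ boxes with sides at most $1$, and let $\cE$ be the one containing the largest part of $S$. \end{proof}

\section{Proof of Theorem \ref{main}}\label{s:main}

In this section we assume Proposition \ref{p:colour}. Let $c := 1/(2C_{1})$, let $d$ be large, and set
\begin{displaymath} \epsilon := \tfrac{1}{2}d^{-c} \quad \text{and} \quad \kappa := \epsilon/d. \end{displaymath}
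Thus $\epsilon^{C_{1}}d = 2^{-C_{1}}\sqrt{d}$. Fix $0 < \alpha \leq d/2 - 2\epsilon$. The letter $R$ stands for an element of $2^{\N}$.

\subsection*{Step 1. Decomposition of a Katz--Tao set} For $F \in L^{2}([0,1)^{d})$ and $\lambda \in \R$, define
\begin{displaymath} \cM_{\lambda}(F) := \sup_{|h|,|k| \leq |F|} \Big| \iint h(x)k(y)e(-\lambda x \cdot y) \, dx \, dy \Big|. \end{displaymath}
This is a continuous and even function of $\lambda$.

\begin{proposition}\label{p:partition} Let $R$ be sufficiently large in terms of $d$, let $X \subset [0,R)^{d}$ be a Katz--Tao $(d/2)$-set, and let $Y := R^{-1}X$. Then $Y$ can be partitioned into $\lesssim 1$ Borel sets such that every $F \in L^{2}$ supported on one of them satisfies
\begin{equation}\label{e:partition} \int_{R}^{R^{1 + \kappa}} \cM_{\lambda}(F) \, d\lambda \lesssim R^{\epsilon + \kappa}\|F\|_{1}^{2} + R^{-d/2 - 1}\|F\|_{2}^{2}. \end{equation}
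\end{proposition}

\begin{proof} Write $X = P + [0,1)^{d}$ with $P \subset \Z^{d}$, so $\# P \leq 2R^{d/2}$. If a subset $P' \subset P$ has $E(P') \geq R^{3d/2 - 30}$, then $\# P' \geq R^{d/2 - 10}$ and $E(P') \geq R^{-31}(\# P')^{3}$. So, Theorem \ref{t:BSG} applies to $P'$ with $M = R^{31}$. Starting from $P$, we keep removing the subsets given by that theorem until the remaining set $P_{0}$ has $E(P_{0}) < R^{3d/2 - 30}$. This gives a partition $Y = Y_{0} \cup Y_{1} \cup \ldots \cup Y_{n}$ into unions of dyadic $(1/R)$-cubes, where $Y_{0}$ corresponds to $P_{0}$, and
\begin{equation}\label{e:pieces} |Y_{i}| \geq R^{-d/2 - C_{0}} \quad \text{and} \quad |Y_{i} - Y_{i}| \leq R^{-d/2 + C_{0}}, \qquad 1 \leq i \leq n. \end{equation}
The constant $C_{0}$ is absolute, because factors depending only on $d$ are at most $R$. Note that $n \leq 2R^{C_{0}}$.

The set $Y_{0}$ is one class of our partition. Let $\mathcal{T}$ be the operator on $L^{2}(Y_{0})$ with kernel $e(-\lambda x \cdot y)$, where $\lambda \geq R$. The kernel of $\mathcal{T}\mathcal{T}^{\ast}$ is $\widehat{\mathbf{1}_{Y_{0}}}(\lambda(x - x'))$, and
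\begin{displaymath} \|\widehat{\mathbf{1}_{Y_{0}}}\|_{4}^{4} = \|\mathbf{1}_{Y_{0}} \ast \mathbf{1}_{Y_{0}}\|_{2}^{2} \lesssim R^{-3d}E(P_{0}) \leq R^{-3d/2 - 30}. \end{displaymath}
By Schur's test and H\"older's inequality,
\begin{displaymath} \|\mathcal{T}\|^{2} \leq |Y_{0}|^{3/4}\lambda^{-d/4}\|\widehat{\mathbf{1}_{Y_{0}}}\|_{4} \lesssim R^{-d - 7}. \end{displaymath}
Thus $\cM_{\lambda}(F) \lesssim R^{-d/2 - 3}\|F\|_{2}^{2}$ for $F \in L^{2}(Y_{0})$, which implies \eqref{e:partition}.

Let $K := R^{2C_{0} + 3}$. By \eqref{e:pieces} and the Katz--Tao condition, each $Y_{i}$ with $i \geq 1$ meets at least $\tfrac{1}{2}R^{-C_{0}}r^{-d/2}$ dyadic cubes of any dyadic side-length $r \in [1/R,1]$. Hence $Y_{i}$ is $(R,K)$-spread. We choose $d_{0}$ so large that $2^{-C_{1}}\sqrt{d_{0}} \geq 2C_{0} + 3$ and $d_{0}^{-c} < \tfrac{1}{2}$. Then Proposition \ref{p:colour} applies. The remaining classes of our partition are the unions of the sets $Y_{i}$ of a given colour.

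Let $F$ be supported on such a class, and write $F_{i} := F\mathbf{1}_{Y_{i}}$. We estimate the pairs $(i,j)$ with $\gamma(Y_{i},\lambda Y_{j}) \leq K$ trivially, and the others by Lemma \ref{l:correlation}:
\begin{displaymath} \cM_{\lambda}(F) \leq \sum_{i,j \, : \, \gamma(Y_{i},\lambda Y_{j}) \leq K} \|F_{i}\|_{1}\|F_{j}\|_{1} + \frac{R^{-d/2 + C_{0}}}{K}\Big( \sum_{i} \|F_{i}\|_{2} \Big)^{2}. \end{displaymath}
The second term is at most $2R^{-d/2 - 3}\|F\|_{2}^{2}$, by Cauchy--Schwarz. In the first term only pairs of the same colour contribute. By Proposition \ref{p:colour}, the values $\lambda \in [R,R^{1 + \kappa}]$ for which such a pair is present are covered by $\lesssim R^{\epsilon + \kappa}$ unit intervals. Integration gives \eqref{e:partition}. \end{proof}

\begin{remark} The partition cannot be omitted. Let $d = 2k$, and let $Y$ consist of the dyadic $(1/R)$-cubes meeting $[0,1)^{k} \times \{0\}$ or $\{0\} \times [0,1)^{k}$. Then $\cM_{\lambda}(\mathbf{1}_{Y}) \sim |Y|^{2}$ for all $\lambda \in [R,2R]$. \end{remark}

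\subsection*{Step 2. Induction on the thickness of the sphere} Fix $\psi \in C_{c}^{\infty}(\B(3))$ with $0 \leq \psi \leq 1$ and $\psi = 1$ on $\B(2)$. Let $\bA(R)$ be the least constant such that
\begin{equation}\label{e:shell} R\int_{\{\xi \, : \, | |\xi|^{2}/2 - b| \leq 1/R\}} |\hat{f}(\xi)|^{2}\psi(\xi) \, d\xi \leq \bA(R)\|f\|_{2}^{2} \end{equation}
for all $b \in \R$, all Katz--Tao $\alpha$-sets $X$, and all $f \in L^{2}(X)$. Trivially $\bA(R) \leq R$. Let $\rho \in [R^{1 - \kappa},2R^{1 - \kappa})$ be dyadic. We claim that for large $R$,
\begin{equation}\label{e:recursion} \bA(R) \lesssim \bA(\rho) + 1. \end{equation}
Since $\lesssim \log \log R$ iterations lead to a bounded scale, it will follow that
\begin{equation}\label{e:polylog} \bA(R) \lesssim (\log R)^{C_{d}}, \qquad R \geq 2. \end{equation}

Fix $b,X,f$. Choose a Schwartz function $\phi \geq 0$ on $\R$ with $\phi \geq 1$ on $[-1,1]$, and $\hat{\phi}$ supported in $[-1,1]$. Define the positive semidefinite form
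\begin{align*} \cQ(f,f') & := R\int \phi(R(\tfrac{1}{2}|\xi|^{2} - b))\hat{f}(\xi)\overline{\widehat{f'}(\xi)}\psi(\xi) \, d\xi\\
& = \int \hat{\phi}(t/R)e(-tb)\cS_{t}(f,f') \, dt, \end{align*}
where
\begin{displaymath} \cS_{t}(f,f') := \iint f(x)\overline{f'(y)}k_{t}(x - y) \, dx \, dy, \qquad k_{t}(z) := \int e(\tfrac{t}{2}|\xi|^{2} - z \cdot \xi)\psi(\xi) \, d\xi. \end{displaymath}
The left hand side of \eqref{e:shell} is at most $\cQ(f,f)$.

We make two reductions. If $|t| \leq R$ and $|z| \geq 4R$, integration by parts gives $|k_{t}(z)| \lesssim |z|^{-d - 2}$. Split $f$ according to the dyadic cubes $Q$ of side-length $R$. Using Schur's test for pairs of cubes at distance at least $4R$, and Cauchy--Schwarz for $\cQ$ otherwise, we get
\begin{displaymath} \cQ(f,f) \lesssim \sum_{Q} \cQ(f\mathbf{1}_{Q},f\mathbf{1}_{Q}) + \|f\|_{2}^{2}. \end{displaymath}
After a translation, we may therefore assume that $X \subset [0,R)^{d}$. Next, apply Proposition \ref{p:partition} to $X$. There are $\lesssim 1$ classes, so by Cauchy--Schwarz for $\cQ$ we may also assume that $F(x) := f(Rx)$ is supported on one class.

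Let $\chi \in C_{c}^{\infty}((-2,2))$ equal $1$ on $[-1,1]$. We split the $t$-integral defining $\cQ(f,f)$ with the cut-offs $\chi(t/\rho)$ and $1 - \chi(t/\rho)$. The first part equals
\begin{displaymath} \int m(\tfrac{1}{2}|\xi|^{2} - b)|\hat{f}(\xi)|^{2}\psi(\xi) \, d\xi, \qquad m(u) := \int \hat{\phi}(t/R)\chi(t/\rho)e(tu) \, dt. \end{displaymath}
Here $|m(u)| \lesssim \rho(1 + \rho|u|)^{-2}$. Summing \eqref{e:shell} at scale $\rho$ over the values $b + j/\rho$, $j \in \Z$, we see that this part is $\lesssim \bA(\rho)\|f\|_{2}^{2}$.

The second part is $\lesssim \int_{\rho \leq |t| \leq R} |\cS_{t}(f,f)| \, dt$. By the formula for the Fourier transform of an imaginary Gaussian,
\begin{displaymath} k_{t}(x - y) = c_{t}|t|^{-d/2}\int \hat{\psi}(w) \, e\Big(-\frac{|x - y - w|^{2}}{2t}\Big) \, dw, \qquad |c_{t}| = 1. \end{displaymath}
For fixed $w$, the exponential is the product of $e(x \cdot y/t)$, a unimodular function of $x$, and a unimodular function of $y$. Rescaling by $R$, we obtain
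\begin{displaymath} |\cS_{t}(f,f)| \lesssim |t|^{-d/2}R^{2d}\cM_{\lambda}(F), \qquad \lambda := R^{2}/|t| \in [R,R^{1 + \kappa}]. \end{displaymath}
We have $|dt/d\lambda| \leq 1$ and $|t|^{-d/2} \leq R^{-d/2 + \epsilon/2}$. Also, $\|F\|_{2}^{2} = R^{-d}\|f\|_{2}^{2}$, and $\|F\|_{1}^{2} \leq 2R^{\alpha - d}\|F\|_{2}^{2}$ because $|X| \leq 2R^{\alpha}$. By \eqref{e:partition},
\begin{displaymath} \int_{\rho \leq |t| \leq R} |\cS_{t}(f,f)| \, dt \lesssim (R^{\alpha - d/2 + 3\epsilon/2 + \kappa} + R^{-1 + \epsilon/2})\|f\|_{2}^{2} \lesssim \|f\|_{2}^{2}, \end{displaymath}
since $\alpha \leq d/2 - 2\epsilon$ and $\kappa \leq \epsilon/2$. This proves \eqref{e:recursion}.

\subsection*{Step 3. From Katz--Tao sets to measures} Let $X \subset [0,R)^{d}$ be a Katz--Tao $\alpha$-set, and let $f \in L^{2}(X)$. For $\omega \in S^{d - 1}$, the fundamental theorem of calculus gives
\begin{displaymath} |\hat{f}(\omega)|^{2} \lesssim R\int_{1}^{1 + 1/(2R)} \big( |\hat{f}(\tau\omega)|^{2} + R^{-2}|\nabla \hat{f}(\tau \omega)|^{2} \big) \, d\tau. \end{displaymath}
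We integrate in $\omega$, and apply \eqref{e:shell} with $b = \tfrac{1}{2}$ to the functions $f$ and $x_{j}f/R$. This gives $\|\hat{f}\|_{L^{2}(\sigma)}^{2} \lesssim \bA(R)\|f\|_{2}^{2}$. By duality, and since translating $\widehat{g\sigma}$ amounts to modulating $g$,
\begin{equation}\label{e:dual} \int_{X + z} |\widehat{g\sigma}|^{2} \lesssim \bA(R)\|g\|_{L^{2}(\sigma)}^{2}, \qquad z \in \R^{d}. \end{equation}

Now let $\mu$ be an $\alpha$-Frostman measure, and $r \geq 2$. Let $\nu$ be the image of $d^{-d}r^{\alpha}\mu$ under $x \mapsto rx$. After a translation, which is harmless for the same reason, $\nu$ is supported in $[0,R)^{d}$ with $R \sim r$. It satisfies $\nu(Q) \leq \ell(Q)^{\alpha}$ for all cubes $Q$.

Order the dyadic unit cubes $q \subset [0,R)^{d}$ so that those inside any given dyadic cube are consecutive. Assign to them adjacent half-open intervals $I_{q} \subset \R$ of lengths $\nu(q) \leq 1$, in this order. For $u \in [0,1)$, let $X(u)$ be the union of the cubes $q$ such that $I_{q}$ meets $u + \Z$. Then $|X(u) \cap Q| \leq \nu(Q) + 1$ for dyadic cubes $Q$ with $\ell(Q) \geq 1$. So, $X(u)$ is a Katz--Tao $\alpha$-set, and
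\begin{displaymath} \sum_{q} \nu(q)\mathbf{1}_{q} = \int_{0}^{1} \mathbf{1}_{X(u)} \, du. \end{displaymath}
The function $G := \widehat{g\sigma}$ equals its convolution with a fixed Schwartz function, so
\begin{displaymath} \sup_{q} |G|^{2} \lesssim \sum_{z \in \Z^{d}} (1 + |z|)^{-2d}\int_{q + z}|G|^{2}. \end{displaymath}
Combining the last two displays with \eqref{e:dual}, we get $\int |G|^{2} \, d\nu \lesssim \bA(R)\|g\|_{L^{2}(\sigma)}^{2}$. By \eqref{e:polylog}, this is \eqref{e:extension}. Finally,
\begin{displaymath} \Big| \int \hat{\mu}(r\omega)g(\omega) \, d\sigma(\omega) \Big|^{2} = \Big| \int \widehat{g\sigma}(rx) \, d\mu(x) \Big|^{2} \leq \mu(\R^{d})\int |\widehat{g\sigma}(rx)|^{2} \, d\mu(x), \end{displaymath}
and \eqref{e:decay} follows by duality. Theorem \ref{main} is proved. \qed

\section{Proofs of Corollary \ref{cor} and Proposition \ref{p:colour}}\label{s:colour}

We begin with Proposition \ref{p:colour}, whose proof uses only Section \ref{s:prelim}. We take $R$ so large that all constants depending only on $d$ and $\epsilon$ are at most $R$, and hence at most $K$. Let $A,B$ be $(R,K)$-spread sets, and write
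\begin{displaymath} \Lambda(L) := \{t \in \R : \gamma(A,tB) \leq L\}, \qquad L \geq K. \end{displaymath}
This set is symmetric in $A$ and $B$. Assume that
\begin{equation}\label{e:counter} \text{some interval of length $R$ contains $\geq R^{\epsilon}$ $1$-separated points of $\Lambda(K)$.} \end{equation}
In \textbf{Steps 1--3} we show that neighbourhoods of $A$ and $B$ contain large parts of two planes of dimension $\lfloor d/4 \rfloor$. In \textbf{Step 4} we define the colouring by the directions of such planes, and check that $A$ and $B$ have different colours.

\subsection*{Step 1. Sums and products of dilation parameters} Let $L,L' \geq K$. By Lemma \ref{l:gamma}(a)--(c),
\begin{equation}\label{e:sums} [-1,1] \subset \Lambda(L) \quad \text{and} \quad \Lambda(L) \pm \Lambda(L') \subset \Lambda(LL'). \end{equation}
Let $T \geq 1$ and $|t| \leq 2T$, and write $U := \B(1/T)$. The same lemma gives
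\begin{equation}\label{e:thicken} \gamma(A_{T},tB_{T}) \leq \gamma(A,tB)\gamma(A,tU)\gamma(U,tB_{T}) \leq K\gamma(A,tB). \end{equation}

\begin{lemma}\label{l:ring} Let $T \in \Lambda(L) \cap [1,R]$ and $t_{1},t_{2} \in \Lambda(L) \cap (0,2T]$. Then,
\begin{equation}\label{e:smallSum} |A_{T} + (t_{1}/T)A_{T}| \leq L^{9}T^{-d/2} \leq L^{10}|A_{T}|, \end{equation}
and $t_{1}t_{2}/T \in \Lambda(L^{14})$. \end{lemma}

\begin{proof} Let $\theta := t_{1}/T$. By Lemma \ref{l:gamma}(b) and \eqref{e:thicken}, we have $\gamma(A_{T} + \theta A_{T},TB_{T}) \leq L^{4}$. Since $B$ is spread, $|TB_{T}| \geq L^{-1}T^{d/2}$. Lemma \ref{l:gamma}(d) gives the first inequality in \eqref{e:smallSum}, and the second holds because $A$ is spread. By \eqref{e:ruzsa}, the set $\theta A_{T}$ is covered by at most $L^{10}$ translates of $A_{T} - A_{T}$. Therefore,
\begin{displaymath} \gamma(A,\theta t_{2}B) = \gamma(\theta A,t_{2}B) \leq L^{10}\gamma(A_{T},t_{2}B)^{2} \leq L^{14}. \qedhere \end{displaymath}
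\end{proof}

\subsection*{Step 2. Finding the scale $T$} Let $c_{1} > 0$ be a small absolute constant, determined by Steps 3 and 4. We claim that if $C_{1}$ is large enough, then there exist $\eta_{\ast} = \eta_{\ast}(\epsilon) > 0$, numbers
\begin{equation}\label{e:TL} T \in [R^{\eta_{\ast}},R] \quad \text{and} \quad L \in [K,T^{c_{1}d}], \end{equation}
and a finite union of intervals $\Omega \subset (0,T]$, such that
\begin{equation}\label{e:Omega} \{T\} \cup \Omega \subset \Lambda(L) \quad \text{and} \quad |\Omega| \geq T^{0.99}. \end{equation}

Let $\mathbf{P}(s,\eta,L)$ be the following statement: there are a closed interval $I$ with $1 \leq |I| \leq R$ and a $1$-separated set $\Sigma \subset \Lambda(L) \cap I$ such that $\# \Sigma \geq R^{\eta}|I|^{s}$. By \eqref{e:counter}, the statement $\mathbf{P}(\epsilon/2,\epsilon/2,K)$ is true. With $c_{0} := 10^{-4}$, we will show that
\begin{equation}\label{e:upgrade} \mathbf{P}(s,\eta,L) \quad \Longrightarrow \quad \mathbf{P}((1 + c_{0})s,\eta/3,L^{56}), \qquad 0 < s \leq 0.99, \end{equation}
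provided that $R$ is large in terms of $d$, $s$ and $\eta > 0$.

Take $I,\Sigma$ as in $\mathbf{P}(s,\eta,L)$. Replace $I$ by a closed subinterval $I'$ of length at least $1$ which maximises $\#(\Sigma \cap I')/|I'|^{s}$, and replace $\Sigma$ by $\Sigma \cap I'$. Write $T := |I|$ for the new interval. We still have $\# \Sigma \geq R^{\eta}T^{s} > 1$. By maximality, both endpoints of $I$ lie in $\Sigma$, so $T \in \Lambda(L^{2})$. Maximality also gives the non-concentration estimate
\begin{equation}\label{e:frostman} \#(\Sigma \cap J) \leq (|J|/T)^{s}\# \Sigma \qquad \text{for all intervals $J$ with } |J| \geq 1. \end{equation}
If $T^{c_{0}s} \leq R^{\eta/2}$, then $I$ and $\Sigma$ already witness the conclusion of \eqref{e:upgrade}. So, assume that $T^{c_{0}s} > R^{\eta/2}$.

Let $\Sigma'$ consist of every $q^{\mathrm{th}}$ element of $\Sigma$, starting from the smallest, where $q := \lfloor \# \Sigma/T^{s} \rfloor$. Then $T^{s} \leq \# \Sigma' \leq 3T^{s}$, and \eqref{e:frostman} gives $\#(\Sigma' \cap J) \leq 3|J|^{s}$ for $|J| \geq 1$. Hence the set
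\begin{displaymath} \Theta := 1 + T^{-1}(\Sigma' - \min I) \subset [1,2] \end{displaymath}
satisfies the hypotheses of Theorem \ref{t:GKZ} with $C = 3$ and $\delta := (\# \Theta)^{-1/s}$. Note that $\delta \leq 1/T$ and $\delta \sim 1/T$. Since $s \leq 0.99$, the exponent $\tau = 2c_{0}s$ is admissible. Thus, one of the sets $T(\Theta + \Theta)$ and $T(\Theta \cdot \Theta)$ contains
\begin{displaymath} \gtrsim T^{(1 + 2c_{0})s} \geq R^{\eta/2}T^{(1 + c_{0})s} \end{displaymath}
$1$-separated points. Both sets lie in $[T,4T]$, so a third of these points lie in one interval of length $T$. Moreover, $T\Theta \subset \Lambda(L^{4})$ by \eqref{e:sums}. By \eqref{e:sums} and Lemma \ref{l:ring}, both sets are contained in $\Lambda(L^{56})$. This proves \eqref{e:upgrade}.

After $n = O(\log(1/\epsilon))$ applications of \eqref{e:upgrade}, the exponent $s$ exceeds $0.99$. So, $\mathbf{P}(0.99,\eta_{\ast},L_{\ast})$ holds with
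\begin{displaymath} \eta_{\ast} := 3^{-n}\epsilon/2 \quad \text{and} \quad L_{\ast} := K^{56^{n}}. \end{displaymath}
Take the corresponding $I$ and $\Sigma$, and shrink $I$ until its endpoints lie in $\Sigma$. Set
\begin{displaymath} T := |I|, \qquad L := L_{\ast}^{3}, \qquad \Omega := (\Sigma \, \setminus \, \{\max I\}) - \min I + (0,1). \end{displaymath}
Then $|\Omega| = \# \Sigma - 1$, and \eqref{e:Omega} follows from \eqref{e:sums}. The inequality $2T \geq \# \Sigma \geq R^{\eta_{\ast}}T^{0.99}$ shows that $T \geq R^{\eta_{\ast}}$. Finally,
\begin{displaymath} \log_{T} L \leq 3 \cdot 56^{n}\eta_{\ast}^{-1}\epsilon^{C_{1}}d \leq \epsilon^{C_{1} - O(1)}d \leq c_{1}d, \end{displaymath}
if $C_{1}$ is a sufficiently large absolute constant. This gives \eqref{e:TL}.

\subsection*{Step 3. Finding the planes} Let $m := \lfloor d/4 \rfloor$. Since $R \leq L \leq R^{c_{1}d}$, we have $d \geq 1/c_{1}$, and in particular $m \geq d/5$. We claim that there are an $m$-dimensional subspace $V$ and $x \in \R^{d}$ such that
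\begin{equation}\label{e:plane} \mathcal{H}^{m}(A_{T} \cap (x + V)) \geq T^{-m/6}. \end{equation}
By symmetry, the same will then hold for $B_{T}$, with another plane.

Write $D := A_{T}$ and $h := \log_{T} L \leq c_{1}d$. By \eqref{e:smallSum} and \eqref{e:Omega}, we have $|D| \leq L^{9}T^{-d/2}$, and $|D + \theta D| \leq L^{10}|D|$ for $\theta \in \{1\} \cup T^{-1}\Omega$. Proposition \ref{p:box}, with $\Theta = T^{-1}\Omega$, produces a box $\cE$ satisfying
\begin{equation}\label{e:box} |\cE| \leq T^{d/100 + O(h)}|D| \quad \text{and} \quad |D \cap \cE| \geq T^{-O(h)}|D|. \end{equation}
Let the sides of $\cE$ be $T^{-a_{1}},\ldots,T^{-a_{d}}$, where $0 \leq a_{1} \leq \ldots \leq a_{d}$. We derive two inequalities for these exponents.

The first part of \eqref{e:box} gives $\sum a_{i} \geq 0.49d - O(h)$. The set $D$ is covered by $\lesssim T^{d}|D|$ balls of radius $1/T$, and each of them meets $\cE$ in measure $\lesssim \prod_{i} T^{-\max\{a_{i},1\}}$. So, the second part of \eqref{e:box} gives $\sum \max\{a_{i} - 1,0\} \leq O(h)$. Together,
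\begin{equation}\label{e:sides1} \sum_{i} \min\{a_{i},1\} \geq 0.49d - O(h). \end{equation}
Next, apply \eqref{e:ruzsa} with $D' = D \cap \cE$. Since $|D + D| \leq L^{10}|D|$, the set $A \subset D$ is covered by $T^{O(h)}$ translates of $\cE - \cE$. Using that $A$ is spread at scale $T^{-1/2}$, we find
\begin{displaymath} L^{-1}T^{-d/4} \leq |A_{\sqrt{T}}| \leq T^{O(h)}\prod_{i} T^{-\min\{a_{i},1/2\}}, \end{displaymath}
or in other words
\begin{equation}\label{e:sides2} \sum_{i} \min\{a_{i},\tfrac{1}{2}\} \leq \tfrac{d}{4} + O(h). \end{equation}

By \eqref{e:sides2}, at most $d/2 + O(h)$ of the exponents exceed $\tfrac{1}{2}$. If $c_{1}$ is small, it follows that $a_{m} \leq \tfrac{1}{2}$. The function $2\min\{a,\tfrac{1}{2}\} - \min\{a,1\}$ is non-negative for $a \geq 0$, and equals $a$ on $[0,\tfrac{1}{2}]$. Therefore \eqref{e:sides1} and \eqref{e:sides2} imply
\begin{displaymath} a_{1} + \ldots + a_{m} \leq d/100 + O(h). \end{displaymath}
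Let $V$ be spanned by the first $m$ axes of $\cE$. By \eqref{e:box}, the density of $D$ in $\cE$ is at least $T^{-d/100 - O(h)}$. By Fubini's theorem, the same is true in some slice of $\cE$ parallel to $V$. That slice meets $D$ in $\mathcal{H}^{m}$-measure at least
\begin{displaymath} T^{-d/50 - O(h)} \geq T^{-d/30} \geq T^{-m/6}, \end{displaymath}
if $c_{1}$ is small. This is \eqref{e:plane}.

\subsection*{Step 4. The colouring} The following definitions do not depend on the sets $A,B$ above. Partition the Grassmannian of $m$-dimensional subspaces of $\R^{d}$ into $\lesssim 1$ cells, so small that for $V,W$ in a common cell, the orthogonal projection $\pi_{V} \colon W \to V$ has Jacobian at least $\tfrac{1}{2}$. Let
\begin{displaymath} T_{j} := R^{2^{-j}}, \qquad 1 \leq j \leq \lceil \log_{2}(1/\eta_{\ast}) \rceil. \end{displaymath}
For an $(R,K)$-spread set $Z$, say that an $m$-dimensional subspace $V$ is \emph{$j$-rich} if
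\begin{displaymath} \mathcal{H}^{m}(Z_{T_{j}} \cap (x + V)) \geq T_{j}^{-m/3} \quad \text{for some } x \in \R^{d}. \end{displaymath}
For every $j$, choose one $j$-rich subspace and record its cell, or record the symbol $\emptyset$ if there is none. The resulting sequence is the colour of $Z$. The number of colours depends only on $d$ and $\epsilon$.

Suppose, to reach a contradiction, that the sets $A,B$ in \eqref{e:counter} have the same colour. Choose $j$ such that $S := T_{j}$ satisfies $S \leq T \leq S^{2}$. Since $A_{T} \subset A_{S}$ and $T^{-m/6} \geq S^{-m/3}$, it follows from \eqref{e:plane} that $A$ has a $j$-rich subspace, and so does $B$. The chosen subspaces $V$ and $W$ lie in a common cell. For suitable $x,y \in \R^{d}$, the sets
\begin{displaymath} A' := (A_{S} - x) \cap V \quad \text{and} \quad B' := (B_{S} - y) \cap W \end{displaymath}
both have $\mathcal{H}^{m}$-measure at least $S^{-m/3}$.

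By \eqref{e:Omega}, some interval of length $S$ meets $\Omega$ in measure at least $\tfrac{1}{2}ST^{-0.01} > S^{0.9}$. Taking the difference of two of its points, we find $t \in \Lambda(L^{2})$ with $S^{0.9} \leq t \leq S$. Since $a \cdot b = a \cdot \pi_{V}b$ for $a \in V$, it follows from \eqref{e:thicken} that
\begin{displaymath} \gamma(A',t\pi_{V}B') \leq \gamma(A',tB') \leq \gamma(A_{S},tB_{S}) \leq L^{3}. \end{displaymath}
We now apply Lemma \ref{l:gamma}(d) inside $V \cong \R^{m}$:
\begin{displaymath} L^{6} \geq \mathcal{H}^{m}(A')\mathcal{H}^{m}(t\pi_{V}B') \geq \tfrac{1}{2}t^{m}S^{-2m/3} \geq \tfrac{1}{2}S^{m/5} \geq \tfrac{1}{2}T^{d/50}. \end{displaymath}
This contradicts $2 \leq L \leq T^{c_{1}d}$ if $c_{1} < 1/350$. Hence \eqref{e:counter} fails for sets of the same colour, and Proposition \ref{p:colour} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}] Part (i) combines Theorem \ref{main} with \eqref{e:LR}. For (ii), note that $\beta_{d}$ is non-decreasing, so $\beta_{d}(\alpha) \geq \min\{\alpha,d/2 - d^{-c}\}$. In the stated range this exceeds both $(d - 1)/2$ and $(d - 1)\alpha/d$, because $d^{-c} < \tfrac{1}{2}$. For (iii), the examples of Barcel\'o, Bennett, Carbery, Ruiz, and Vilela \cite{BBCRV}, see also \cite{Du}, show that
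\begin{displaymath} \beta_{d}^{\mathrm{par}}(\alpha) \leq \frac{(d - 1)(\alpha + 1)}{d + 1} < \alpha, \qquad \frac{d - 1}{2} < \alpha < d. \qedhere \end{displaymath}
\end{proof}

\end{document}
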